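# A Bogomolov inequality and an existence theorem for holonomic DQ-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bogomolov inequality for semistable sheaves with projective Lagrangian support on a symplectic variety, with no restriction on the singularities or multiplicities of the support. The extremal reflexive sheaves are Cohen–Macaulay. On a projective symplectic variety, a Lagrangian cycle is the cycle of a good holonomic DQ-module exactly when it carries an extremal sheaf of slope zero, and every such module has a lattice with Cohen–Macaulay classical limit. The main tool is a substitute, in characteristic $p$, for Frobenius pull-back along a singular Lagrangian.

**Contents**

1. Introduction and statement of the results
2. Reminders on semistable sheaves
3. An approximate prequantum bundle along $\Lambda$
4. Lattices along $\Lambda$ in characteristic $p$
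5. DQ-modules, after Fedosov
6. Proof of the main theorems and an example

## 1. Introduction and statement of the results

Let $X$ be a smooth quasi-projective complex variety of dimension $2n\ge4$, with an algebraic symplectic form $\omega$ and an ample class $H$. Let $\mathcal A$ be the canonical DQ-algebroid of $X$, taken in the Zariski topology (see §5.1). We use the terminology of [KS12].

- A coherent $\mathcal A[\hbar^{-1}]$-module $\mathcal M$ is *holonomic* if its support is Lagrangian.
- A *lattice* is a coherent $\mathcal A$-submodule $\mathcal N$ generating $\mathcal M$, and $\mathcal M$ is *good* if it has a lattice.
- The *cycle* $[\mathcal M]$ is the $n$-dimensional cycle of the coherent sheaf $\operatorname{gr}\mathcal N=\mathcal N/\hbar\mathcal N$. It is independent of the lattice.

We want to know which Lagrangian cycles occur in this way. The answer will involve coherent sheaves $F$ satisfying the hypothesis

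> (1.1) $F$ is pure of dimension $n$, and its support $\Lambda$ is projective and Lagrangian.

Here Lagrangian means that $\omega$ vanishes on the smooth locus of the reduced variety $\Lambda$. The singularities of $\Lambda$ are arbitrary, and $F$ need not be an $\mathcal O_\Lambda$-module.

The localized Chern character defines the Mukai vector
$$v(F)=\operatorname{ch}(F)\sqrt{\operatorname{td}X}\in CH_*(\Lambda)_{\mathbb Q},$$
whose top component is the cycle $[F]$. Fix $\theta\in\operatorname{Pic}(X)_{\mathbb Q}$ and set
$$v_j(F)=\int e^{-\theta}\,v(F)\,H^{n-j},\qquad 0\le j\le n .$$
The *$\theta$-slope* of $F$ is $v_1/v_0$, and $F$ is *$\theta$-semistable* if no nonzero subsheaf has larger $\theta$-slope. For $\theta=0$ this is the usual slope semistability, and we omit $\theta$. Two classes on $\Lambda$ are *numerically equivalent*, written $\equiv$, if they have the same degree against every $\operatorname{ch}_j(V)$, for $V$ a vector bundle on $X$.

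**Example 1.1.** Let $X=T^*P$ with $P$ smooth and projective. A torsion-free Higgs sheaf $V$ on $P$ defines a sheaf $F$ satisfying (1.1), and $v(F)$ pushes forward to $\operatorname{ch}(V)e^{-K_P/2}$. For $\theta=c_1(V)/\operatorname{rk}V-K_P/2$, the next two theorems specialize to Simpson's inequality and his local freeness theorem for semistable Higgs sheaves [Si].

**Theorem 1.2.** *Let $F$ satisfy (1.1) and be $\theta$-semistable. Then*
$$2\,v_0(F)\,v_2(F)\le v_1(F)^2 .$$

Adding a rational multiple of $H$ to $\theta$ changes neither semistability nor $v_1^2-2v_0v_2$. So one can always arrange $v_1=0$.

**Theorem 1.3.** *Assume in addition that $v_1(F)=v_2(F)=0$. Then the reflexive hull $F^{\vee\vee}$ is Cohen–Macaulay and $e^{-\theta}v(F^{\vee\vee})\equiv[F]$. In particular, $F$ itself is Cohen–Macaulay if and only if $v_j(F)=0$ for all $j\ge1$.*

The cycles on which equality is attained with slope zero can be quantized.

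**Theorem 1.4.** *Take $\theta=0$.*

*(a) Let $F$ satisfy (1.1) and be semistable with $v_1(F)=v_2(F)=0$. Then there is a good holonomic module $\mathcal M$ with $[\mathcal M]=[F]$.*

*(b) Assume that $X$ is projective. Then every nonzero good holonomic module has a lattice $\mathcal N$ such that $\operatorname{gr}\mathcal N$ is semistable and Cohen–Macaulay, with $v_j(\operatorname{gr}\mathcal N)=0$ for $j\ge1$.*

*Thus, for $X$ projective, a nonzero effective Lagrangian cycle is the cycle of a good holonomic module if and only if it is the cycle of a semistable sheaf with $v_1=v_2=0$.*

Kashiwara and Schapira proved that Ext groups of holonomic modules are finite dimensional [KS12, KS20]. In the projective case this finiteness is uniform.

**Corollary 1.5.** *Assume that $X$ is projective. For good holonomic $\mathcal M,\mathcal M'$, the dimensions of the $\operatorname{Ext}^i(\mathcal M,\mathcal M')$ over $\mathbb C((\hbar))$ are bounded in terms of $(X,H)$ and the degrees of $[\mathcal M]$ and $[\mathcal M']$.*

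**Corollary 1.6.** *Let $X\to P$ be a flat projective morphism to a smooth connected variety. Assume that all fibres $X_b$ are Lagrangian and that the general fibre is an abelian variety $A$.*

*(a) A semistable sheaf with cycle $r[X_b]$ and with the Hilbert polynomial of $\mathcal O_A^{\oplus r}$ is Cohen–Macaulay.*

*(b) Every $[X_b]$ is the cycle of a good holonomic module.*

The main tool is Theorem 4.4. In characteristic $p$, it turns a semistable Lagrangian sheaf into another one with the same cycle, multiplying $v_j$ by $p^j$. For Higgs sheaves this is the Higgs–de Rham flow of Lan, Sheng and Zuo [LSZ], built on the work of Ogus and Vologodsky [OV]. Langer [La15] used that flow together with boundedness to reprove Simpson's results, and we follow his strategy.

The idea of describing quantizations in characteristic $p$ by differential operators on $X$ comes from [BK, BV, BKTV]; smooth Lagrangians in that setting are studied in [Mu]. Those constructions need $\omega$ to be locally exact, which fails already on ordinary abelian varieties. We work instead with a primitive of $\omega$ to finite order along $\Lambda$, and show that the errors disappear in the classical limit.

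For smooth $\Lambda$, quantizations were constructed in [DS, BGKP, BC]. Maulik, Shen and Yin [MSY] quantize certain sheaves on singular Lagrangians by extension from the smooth locus. The vanishing of the higher Mukai components of a *quantizable* sheaf is due to Baranovsky and Ginzburg, in a manuscript cited in [MSY]; see also [Ba]. Lemma 5.2 derives the case we need from published results. Theorem 1.4(a) is a converse at the level of cycles. We do not prove that $F$ itself is a classical limit.

## 2. Reminders on semistable sheaves

### 2.1. Boundedness

The definitions above make sense over any algebraically closed field. Riemann–Roch gives
$$\chi(F\otimes V)=\int v(F)\operatorname{ch}(V)\sqrt{\operatorname{td}X}.\tag{2.1}$$
We write the Hilbert polynomial of $F$ as $\sum_j a_j(F)\,t^{n-j}/(n-j)!$.

Set $\mathcal E^j(F)=\mathcal Ext^{n+j}(F,\mathcal O_X)$ and $F^{\vee\vee}=\mathcal E^0\mathcal E^0(F)$. A pure sheaf $F$ of dimension $n$ is Cohen–Macaulay exactly when $\mathcal E^j(F)=0$ for $j\ge1$. Its hull $F^{\vee\vee}$ satisfies Serre's condition $S_2$. It is the largest pure sheaf containing $F$ with quotient of dimension $\le n-2$.

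Among sheaves whose cycle is at most a given cycle, the $\theta$-slope differs from $a_1/a_0$ by a bounded amount. Hence the usual arguments [HL] give maximal destabilizing subsheaves and openness of $\theta$-semistability in flat families.

**Theorem 2.1** (Langer [La04, Th. 4.4]). *Fix a polarized projective scheme over a field or a finitely generated ring. Consider the pure $n$-dimensional sheaves on its geometric fibres with given $a_0,a_1$ and a given upper bound for $a_1/a_0$ on subsheaves. Those satisfying $S_2$ and a given lower bound on $a_2$ form a bounded family. So do those with a given Hilbert polynomial.*

Passing to hulls, we see that $a_2$ is bounded above on all the sheaves considered in the theorem.

### 2.2. A variation on a theorem of Langton

We use Langton's argument [Lt] twice: for $\mathcal A$-lattices with $t=\hbar$, and for the lattices of §4 with $t=\varepsilon$. In both cases a lattice $N$ in a fixed module $M$ is locally a finite module without $t$-torsion over a $t$-adically complete Noetherian ring. It has a reduction $\operatorname{red}N$, a sheaf of dimension $n$ supported on $\Lambda$. This is $N/tN$, up to a Morita equivalence in the second case. A submodule $N'\subset N$ is *saturated* if $N/N'$ has no $t$-torsion.

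Let $B\subset\operatorname{red}N$ be the maximal subsheaf of dimension $<n$ if that is nonzero, and the maximal destabilizing subsheaf otherwise. The *elementary modification* of $N$ is the preimage of $B$ in $N$.

**Lemma 2.2.** *Assume that, for every lattice $N$ in $M$, the reduction of each nonzero saturated submodule has dimension $n$ and slope at most that of $\operatorname{red}N$. Then finitely many elementary modifications lead to a lattice with pure semistable reduction.*

*Proof.* Suppose the modifications give an infinite sequence $N_i$. Put $G_i=\operatorname{red}N_i/B_i$, a pure sheaf. There are exact sequences
$$0\to G_i\to\operatorname{red}N_{i+1}\to B_i\to0 .$$
So the slope of $\operatorname{red}N_i$ is constant, and purity persists once it is reached.

If purity is never reached, then $B_{i+1}\cap G_i=0$ for all $i$. If it is reached, the slopes of the $B_i$ do not increase, and they drop whenever $B_{i+1}\cap G_i\ne0$. They are bounded below and have bounded denominators, so they become constant.

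In both cases, for large $i$ we get inclusions $B_{i+1}\subset B_i$ and $G_i\subset G_{i+1}$ with isomorphic cokernels. These cokernels eventually have dimension $\le n-2$. The $G_i$ then lie in one reflexive hull and stabilize.

Renumber so that all the maps $G_i\to G_{i+1}$ are bijective. They are induced by $t\colon N_i/N_{i+1}\to N_{i+1}/N_{i+2}$. Hence the $N_0/N_i$ form a compatible system of flat modules modulo $t^i$ with reduction $G_0$. So $\bigcap N_i$ is a coherent saturated submodule with reduction $B_0$, contrary to the hypothesis. ∎

## 3. An approximate prequantum bundle along $\Lambda$

Let $\Lambda\subset X$ be a projective Lagrangian subvariety with radical ideal $I$. Fix $m\ge1$ and $r\ge3$, and put $J=I^m$.

By a *reduction* of our data we mean the following. Choose a large enough finitely generated subring $R\subset\mathbb C$, smooth over $\mathbb Z$, over which the data are defined. Then take the fibre at any homomorphism $R\to k=\overline{\mathbb F}_p$. Enlarging $R$ excludes any given finite set of primes. We keep the same notation on the fibre.

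On a reduction, let $T$ be the subscheme defined by the Frobenius power $J^{[p]}$. Vector fields of $X$ act on $\mathcal O_T$. Let $s$ be a coordinate on $\mathbb A^1$, and let $\operatorname{Exp}(x)=\sum_{i<p}x^i/i!$.

**Proposition 3.1.** *On a reduction there exist a finite affine cover $(U_a)$ of $X$, line bundles $\mathcal L_a$ on $(T\cap U_a)\times\mathbb A^1$ with connections $\nabla^a$ in the direction of $X$, and isomorphisms $g_{ab}\colon\mathcal L_b\to\mathcal L_a$ on overlaps, such that:*

*(a) the curvature of $\nabla^a$ is $s(\omega-\beta_a)$;*

*(b) if $\partial$ is a local vector field with $\partial^p=0$, then $(\nabla^a_\partial)^p\in s\,\mathcal O_T$;*

*(c) $g_{ab}\nabla^bg_{ab}^{-1}=\nabla^a+s\alpha_{ab}$ and $g_{ab}g_{bc}=\operatorname{Exp}(s\gamma_{abc})\,g_{ac}$;*

*(d) the system $(\mathcal L_a,g_{ab})$ is trivial at $s=0$.*

*Here $\beta_a,\alpha_{ab},\gamma_{abc}$ are local forms on $X$ of degrees $2,1,0$ with coefficients in $J^r$.*

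In (b), $s\,\mathcal O_T$ means $s$ times a function independent of $s$.

### 3.1. A primitive of $\omega$

We begin over $\mathbb C$. Choose a sequence of blow-ups $\pi\colon Y\to X$, with smooth centres above $\Lambda$, such that $\pi^{-1}(\Lambda)$ is the support of a simple normal crossing divisor $E$. Since $n\ge2$, the divisor $E$ is exceptional. Hence $\pi_*\Omega^q_Y(\log E)=\Omega^q_X$, and there is an effective divisor $B$ with support $E$ such that $-B$ is $\pi$-ample.

For an effective divisor $C$ supported on $E$, put $\Omega^\bullet_C=\Omega^\bullet_Y(\log E)(-C)$. This is a complex. After replacing $B$ by a multiple, there is an ideal $\mathfrak b\subset J$ such that, for all $l\ge1$,
$$\pi_*\mathcal O(-lB)=\mathfrak b^l,\qquad R^i\pi_*\Omega^q_{lB}=0\quad(i>0),\qquad \pi^*T_X\subset T_Y(-\log E)(B).\tag{3.1}$$
It follows that $\pi_*\Omega^q_{lB}\subset\mathfrak b^{l-q}\Omega^q_X$ for $l\ge q$. We choose the multiple after spreading out over $R$. By flatness and base change, (3.1) then holds on every reduction, for all $l$ at once.

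Fix $\kappa\ge r+2$ such that $J$ is locally generated by $\kappa-1$ elements. On a reduction,
$$\mathfrak b^{p(\kappa-1)}\subset J^{[p]}.\tag{3.2}$$

Take a finite affine cover $(U_a)$ of $X$. Cover each $\pi^{-1}U_a$ by affine open sets $V_i$ with étale coordinates adapted to $E$. We write $a,b,c$ for the indices below $i,j,l$.

**Lemma 3.2.** *There are alternating cochains $\lambda_i,f_{ij}$ of $\Omega^\bullet_E$ and $\beta_a,\alpha_{ab},\gamma_{abc}$ of $\pi_*\Omega^\bullet_{\kappa B}$ such that*
$$d\lambda_i=\omega-\beta_a,\qquad \lambda_j-\lambda_i=df_{ij}+\alpha_{ab},\qquad f_{ij}+f_{jl}-f_{il}=\gamma_{abc}.\tag{3.3}$$

*Proof.* Every subvariety of $\Lambda$ is dominated by a subvariety of a resolution of $\Lambda$, and is therefore isotropic. So $\pi^*\omega$ restricts to zero on each component of $E$, which means that it is a section of $\Omega^2_E$.

Let $C\ge E$, and let $E_1=\{t=0\}$ be a component of multiplicity $e$ in $C$. The Lie derivative along $t\partial_t$ acts on $\Omega_C^\bullet/\Omega^\bullet_{C+E_1}$ as multiplication by $e$. By Cartan's formula this quotient is acyclic. Thus $\Omega^\bullet_{\kappa B}\to\Omega^\bullet_E$ is a quasi-isomorphism.

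By (3.1), the cover $(\pi^{-1}U_a)$ computes the hypercohomology of $\Omega^\bullet_{\kappa B}$. Represent the class of $\omega$ by a cocycle on this cover. On $(V_i)$ it differs from $\omega$ by a coboundary of $\Omega^\bullet_E$. Up to signs in the naming of the components, this is (3.3). ∎

### 3.2. Proof of Proposition 3.1

Pass to a reduction with $\kappa B\le pE$. Let $Y'$ be the subscheme $p\kappa B$ of $Y$, so that $Y'\subset p^2E$.

**(i) Frobenius lifts.** Lift $R\to k$ to the Witt vectors. On the $p$-adic completion of $V_i$, let $\varphi_i$ be the Frobenius lift that raises the coordinates to the $p$-th power. As in Deligne–Illusie [DI], we get $p$-linear maps modulo $p$
$$\zeta_i=\varphi_i^*/p\colon\Omega^1_C\to\Omega^1_{pC},\qquad h_{ij}\colon\Omega^1_C\to\mathcal O(-pC),$$
where $h_{ij}(df)=(\varphi_jf-\varphi_if)/p$. The values of $\zeta_i$ are closed, and
$$\zeta_j-\zeta_i=d\circ h_{ij},\qquad h_{ij}+h_{jl}=h_{il}.$$
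Since $\zeta_i$ lifts the inverse Cartier operator,
$$\partial^{p-1}\big(\zeta_i(\lambda)(\partial)\big)=-\lambda(\partial)^p\qquad\text{if }\partial^p=0.\tag{3.4}$$

For a section $f$ of $\mathcal O(-E)$ over the Witt vectors, set
$$e_i(f)=\exp\big(sf+s^p\varphi_i(f)/p\big)\quad\bmod\ \mathcal O(-p^2E).$$
This has integral coefficients. Indeed, $\varphi_i(f)=f^p+pf'$ with $f'\in\mathcal O(-pE)$, so $\exp(s^pf')$ stops before degree $p$. The remaining factor $\exp(sf+s^pf^p/p)$ agrees with the Artin–Hasse exponential below degree $p^2$. Reducing modulo $p$, we have on $Y'$
$$e_i(f_1+f_2)=e_i(f_1)e_i(f_2),\qquad d\log e_i(f)=s\,df+s^p\zeta_i(df),$$
$$e_j(f)=e_i(f)\operatorname{Exp}\big(s^ph_{ij}(df)\big).$$

**(ii) Line bundles on $Y'\times\mathbb A^1$.** Put
$$\eta_i=s\lambda_i+s^p\zeta_i(\lambda_i),\qquad u_{ij}=e_i(f_{ij})\operatorname{Exp}\big(s^ph_{ij}(\lambda_j)\big).$$
On $Y'$ we have $\zeta_i(\alpha)=0$, $h_{ij}(\alpha)=0$ and $e_i(\gamma)=\operatorname{Exp}(s\gamma)$. So (3.3) and the identities of (i) give
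$$\eta_j-\eta_i=d\log u_{ij}+s\alpha_{ab},\qquad u_{ij}u_{jl}=\operatorname{Exp}(s\gamma_{abc})\,u_{il},\qquad d\eta_i=s(\omega-\beta_a).$$
The cochains $\alpha,\gamma$ vanish when two indices coincide. Hence the indices above $a$ define a line bundle $\tilde{\mathcal L}_a$ with connection over $U_a$. The $u_{ij}$ with $i$ above $a$ and $j$ above $b$ define an isomorphism $\tilde{\mathcal L}_b\to\tilde{\mathcal L}_a$. These data satisfy (a), (c) and (d), and each $\tilde{\mathcal L}_a$ is trivial on $E\times\mathbb A^1$.

**(iii) Descent to $X$.** By (3.1), the groups $H^2(\pi^{-1}U_a,\mathcal O(-lB)|_B)$ vanish. So $\tilde{\mathcal L}_a$ extends to the formal neighbourhood of $E\times\mathbb A^1$. It then algebraizes over the $\mathfrak b$-adic completion of $\mathcal O(U_a)[s]$.

We now have a line bundle on an iterated blow-up of a regular scheme along regular centres, of degree zero on every contracted curve. By the formula for the Picard group of a blow-up, it is a pull-back. Also $\pi_*\mathcal O_{lB}=\mathcal O_X/\mathfrak b^l$ by (3.1). Therefore $\pi_*\tilde{\mathcal L}_a$ is a line bundle modulo $\mathfrak b^{p\kappa}$ that pulls back to $\tilde{\mathcal L}_a$. Let $\mathcal L_a$ be its restriction to $T\times\mathbb A^1$.

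By (3.1), the connection form in a local frame of $\pi_*\tilde{\mathcal L}_a$ comes from a relative form $\eta$ on $X\times\mathbb A^1$, unique modulo $\pi_*\Omega^1_{p\kappa B}$. By (3.2), this defines $\nabla^a$, and (a), (c), (d) descend. The error forms have coefficients in $\mathfrak b^{\kappa-2}\subset J^r$.

**(iv) The $p$-th powers.** The operator $(\nabla^a_\partial)^p$ is multiplication by
$$\rho(\eta)=\eta(\partial)^p+\partial^{p-1}\big(\eta(\partial)\big).$$
The map $\rho$ is additive and kills logarithmic derivatives. Locally on $Y\times\mathbb A^1$ we have $\eta=\eta_i+d\log u+\eta'$, with $u$ a unit and $\eta'\in\Omega^1_{p\kappa B}$. Since $\partial$ maps $\mathcal O(-lB)$ to $\mathcal O(-(l-1)B)$, the function $\rho(\eta')$ lies in $\mathcal O(-p(\kappa-1)B)$. By (3.4),
$$\rho(\eta_i)=s\,\partial^{p-1}\big(\lambda_i(\partial)\big)+s^{p^2}\big(\zeta_i(\lambda_i)(\partial)\big)^p,$$
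and the last term lies in the same ideal.

So $\rho(\eta)$ modulo $\mathfrak b^{p(\kappa-1)}$ is independent of the choices and is a polynomial in $s$. Its pull-back to $p(\kappa-1)B$ is homogeneous of degree one in $s$. This pull-back is injective, so (b) follows from (3.2). ∎

## 4. Lattices along $\Lambda$ in characteristic $p$

In this section we work on a reduction as in Proposition 3.1, with $p$ odd. We write $\mathrm{Fr}$ for the absolute Frobenius of $X$.

### 4.1. The spinor bundle

Let $\mathcal W$ be the Weyl algebra of $(T_X,\omega)$. It is the $\mathcal O_X$-algebra generated by $T_X$ with relations $\xi\xi'-\xi'\xi=\omega(\xi,\xi')$. Let $\overline{\mathcal W}$ be its quotient by the elements $\xi^p$.

The fibre of $\overline{\mathcal W}$ is the endomorphism algebra of $k[y_1,\dots,y_n]/(y_i^p)$. The resulting projective representation of $Sp_{2n}$ lifts to a linear one, because $Sp_{2n}$ is simply connected. Since $\mathfrak{sp}_{2n}$ is perfect, it acts through the symmetrized quadratic elements of the Weyl algebra. By Weyl group symmetry, the weights are the integer vectors with entries of absolute value $\le(p-1)/2$, each occurring once.

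Let $S$ be the vector bundle associated with this representation. Then $\overline{\mathcal W}=\mathcal End(S)$. If $\pm x_1,\dots,\pm x_n$ are the Chern roots of $T_X$, then
$$\operatorname{ch}(S)=\prod_i\frac{\sinh(px_i/2)}{\sinh(x_i/2)},\qquad \sqrt{\operatorname{td}X}=\prod_i\frac{x_i/2}{\sinh(x_i/2)}.\tag{4.1}$$

### 4.2. Lattices

Let $F$ be a pure sheaf with support $\Lambda$ and generic lengths $\le m$. Then $JF=0$, so $\mathrm{Fr}^*F$ is an $\mathcal O_T$-module. Substitute $s=\varepsilon^{-2}$ and set
$$M_a=\mathrm{Fr}^*F((\varepsilon))\otimes_{\mathcal O_T[s]}\mathcal L_a .$$
Give $M_a$ the tensor product $\nabla$ of the canonical connection and $\nabla^a$, and put $D_\xi=\varepsilon\nabla_\xi$. For coordinate vector fields $\partial_i$, the operators $D_i=D_{\partial_i}$ satisfy
$$[D_i,f]=\varepsilon\,\partial_if,\qquad [D_i,D_j]=(\omega-\beta_a)(\partial_i,\partial_j),\qquad D_i^p\in\varepsilon^{p-2}\mathcal O_T.\tag{4.2}$$

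**Definition 4.1.** A *local lattice* is a coherent $\mathcal O_X[[\varepsilon]]$-submodule $N_a\subset M_a$ that generates $M_a$, is stable under the $D_\xi$, and has $N_a/\varepsilon N_a$ pure of dimension $n$. A *lattice* is a family of local lattices with $g_{ab}N_b=N_a$. It is *graded* if it is stable under $\varepsilon\mapsto-\varepsilon$.

**Lemma 4.2.** *(a) A local lattice, on any open subset of $U_a$, satisfies $JN_a\subset\varepsilon N_a$.*

*(b) A graded lattice exists.*

*Proof.* (a) The form $\omega-\beta_a$ is nondegenerate near $\Lambda$. By (4.2), $N_a/\varepsilon N_a$ is a module over the algebra $\overline{\mathcal W}$ built from this form. So it is locally $G^{\oplus p^n}$ with $G$ pure.

At a generic point of $\Lambda$, the length of $N_a/\varepsilon N_a$ equals that of $\mathrm{Fr}^*F$, which is $p^n$ times that of $F$. Hence $G$ and $F$ have the same generic lengths. By purity, $JG=0$.

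(b) Near each generic point of $\Lambda$, choose one chart $a$ and a graded coherent submodule generating $M_a$. Sum its images under the ordered monomials in the $D_i$ with exponents $<p$. By (4.2) the sum is coherent and stable under the $D_i$. After shrinking, it is a local lattice.

By (a), it is also stable under $\varepsilon^{-1}\alpha(\xi)$ and $\operatorname{Exp}(\pm\varepsilon^{-2}\gamma)$. Transporting it by the $g_{ba}$ therefore gives a lattice over a dense open subset of $\Lambda$.

On each $U_a$, extend it to a coherent submodule generating $M_a$. Then let $N_a$ consist of all sections of $M_a$ lying in this extension at the generic points of $\Lambda$. This enlarges a pure module only in codimension $\ge2$ on its support, so $N_a$ lies in the reflexive hull and is coherent. Its reduction is pure. Stability under the $D_\xi$, the grading and compatibility with the $g_{ab}$ all hold because they hold generically. ∎

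The modules $M_a$ need not glue. However, $J^rN_a\subset\varepsilon^rN_a$, so Proposition 3.1 gives the following.

> (4.3) For $q\le\min(r,p)-2$, the sheaves $N_a/\varepsilon^qN_a$ and the operators $D_\xi$ glue. On the resulting sheaf $N/\varepsilon^qN$ one has $[D_i,D_j]=\omega(\partial_i,\partial_j)$ and $D_i^p=0$.

In particular $N/\varepsilon N$ is a $\overline{\mathcal W}$-module. We define
$$\operatorname{red}N=\mathcal Hom_{\overline{\mathcal W}}(S,N/\varepsilon N),\qquad\text{so that}\quad N/\varepsilon N=S\otimes\operatorname{red}N .$$
By the proof of (a), $[\operatorname{red}N]=[F]$. A *submodule* of $N$ will mean a family of coherent submodules, stable under the $D_\xi$ and compatible with the $g_{ab}$.

### 4.3. Semistable reduction

Let $\psi$ act on $CH_{n-j}(\Lambda)_{\mathbb Q}$ as multiplication by $p^j$.

**Proposition 4.3.** *For each saturated submodule $N'$ of a lattice $N$ there is a subsheaf $F'\subset F$ with $v(\operatorname{red}N')\equiv\psi\,v(F')$. For $N'=N$ one has $F'=F$.*

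*Proof.* Tensor $N'_a[\varepsilon^{-1}]$ with $\mathcal L_a^{-1}$. This gives a submodule of $\mathrm{Fr}^*F((\varepsilon))$ which is stable under the canonical connection and independent of $a$. By Cartier descent it equals $\mathrm{Fr}^*G[\varepsilon^{-1}]$ for a saturated coherent submodule $G\subset F[[\varepsilon]]$; here $\mathrm{Fr}$ fixes $\varepsilon$. Put $F'=G/\varepsilon G$. By Grothendieck's existence theorem, $G$ is algebraic over $k[[\varepsilon]]$. Let $G_K$ be its fibre over $K=k((\varepsilon))$.

Filter $N'_a$ by its intersections with the $I^jN'_a[\varepsilon^{-1}]$. Since $\gamma_{abc}\in I$, the restrictions of the $\mathcal L_a$ to $\Lambda\times\mathbb A^1$ glue to a line bundle $\mathcal L$. For the same reason the graded pieces of the filtration glue. They are formal models, without $\varepsilon$-torsion, of the sheaves $G_j\otimes\mathcal L_K$ on $\Lambda_K$, where
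$$G_j=I^j\mathrm{Fr}^*G_K/I^{j+1}\mathrm{Fr}^*G_K .$$
The class of the special fibre in the Grothendieck group does not depend on the model. So for any vector bundle $V$ on $X$,
$$\chi\big((N'/\varepsilon N')\otimes V\big)=\sum_j\chi(G_j\otimes\mathcal L_K\otimes V)=\sum_j\chi(G_j\otimes V)=\chi(\mathrm{Fr}^*F'\otimes V).$$
The middle equality holds because $\mathcal L$ is a family of line bundles that is trivial at $s=0$.

Thus $\operatorname{ch}(S)\operatorname{ch}(\operatorname{red}N')\equiv\operatorname{ch}(\mathrm{Fr}^*F')$. Flat pull-back by $\mathrm{Fr}$ multiplies a cycle of codimension $n+j$ in $X$ by $p^{n+j}$, so $\operatorname{ch}(\mathrm{Fr}^*F')=p^n\psi\operatorname{ch}(F')$. Now apply (4.1). ∎

Write $\theta=L_0/d$ with $L_0$ a line bundle, and assume $p\equiv1\pmod d$. Then $(p-1)\theta$ is the class of a line bundle.

**Theorem 4.4.** *Let $F$ be $\theta$-semistable. Then there is a graded lattice $N$ such that*
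$$\Phi F:=\operatorname{red}N\otimes\mathcal O\big((1-p)\theta\big)$$
*is $\theta$-semistable. One has $[\Phi F]=[F]$ and $e^{-\theta}v(\Phi F)\equiv\psi\big(e^{-\theta}v(F)\big)$. In particular, $v_j(\Phi F)=p^jv_j(F)$.*

*Proof.* In Proposition 4.3 we have $e^{-p\theta}v(\operatorname{red}N')\equiv\psi(e^{-\theta}v(F'))$. So the $p\theta$-slope of $\operatorname{red}N'$ is $p$ times the $\theta$-slope of $F'$, and the hypothesis of Lemma 2.2 holds for $p\theta$-slopes.

An elementary modification of a graded lattice is again a graded lattice. It is stable under the $D_\xi$ because $S\otimes B$ is a $\overline{\mathcal W}$-submodule. Its reduction is an extension of pure sheaves. It is graded because $B$ is unique. We conclude by Lemmas 4.2(b) and 2.2. ∎

The sheaf $\Phi F$ depends on a choice, and statements about it apply to every choice. Since $\Phi F$ has the same cycle as $F$, the construction can be iterated with the same $p$.

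**Lemma 4.5.** *Let $x\in\Lambda$ be a point of codimension $c$, and put $\ell_j(F)=\operatorname{length}\mathcal E^j(F)_x$. Assume that $\ell_j(F)$ and $\ell_j(\Phi F)$ are finite for $j\ge1$. Then there are integers $t_j\ge0$ such that*
$$p^n\ell_j(\Phi F)=p^{n+c}\ell_j(F)+t_j+t_{j+1}\qquad(j\ge1).$$

*Proof.* Work in a chart, over $A=\mathcal O(U_a)[[\varepsilon]]$. Let $\mathfrak p$ be the prime of $x$, and let $Q^j$ be the localization of $\operatorname{Ext}_A^{n+j}(N_a,A)$ at $(\mathfrak p,\varepsilon)$. There are exact sequences
$$0\to Q^j/\varepsilon Q^j\to\mathcal E^j(N/\varepsilon N)_x\to\ker(\varepsilon\,|\,Q^{j+1})\to0 .$$
The middle term has length $p^n\ell_j(\Phi F)$.

After inverting $\varepsilon$, the module $Q^j$ is a localization of $\mathrm{Fr}^*\mathcal E^j(F)((\varepsilon))\otimes\mathcal L_a^{-1}$. So $Q^j$ is supported on the spectrum of the discrete valuation ring $A_{(\mathfrak p,\varepsilon)}/\mathfrak p$, with generic length $p^{n+c}\ell_j(F)$. This length is the difference of the lengths of the cokernel and the kernel of $\varepsilon$ on $Q^j$. Take $t_j$ to be the length of the kernel. ∎

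## 5. DQ-modules, after Fedosov

### 5.1. The algebroid $\mathcal A$

We recall Fedosov's construction [Fe] over $\mathbb C$, with $\hbar=\varepsilon^2$ and with his fibre variables divided by $\varepsilon$. Give $\mathcal W[[\varepsilon]]$ the parity for which $T_X$ and $\varepsilon$ are odd. Symmetrization identifies $\mathcal W$ with $\operatorname{Sym}T_X$ and defines the *constant term* of a section.

Let $\Gamma$ be a torsion-free symplectic connection on an affine open set. In a symplectic frame, we view it as $d$ plus a form with values in the quadratic elements of $\mathcal W$. Fedosov's recursion produces odd operators
$$\mathfrak D^\Gamma_\xi=\xi+\varepsilon\Gamma_\xi+\sum_{j\ge2}\varepsilon^jr_j(\xi),\qquad r_j\in\Omega^1_X\otimes\mathcal W_{\le j+1},$$
where the first term is $\xi\in\mathcal W$. For coordinate vector fields they satisfy $[\mathfrak D_i^\Gamma,\mathfrak D^\Gamma_j]=\omega(\partial_i,\partial_j)$.

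Let $\mathcal A(\Gamma,\Gamma')$ be the sheaf of even sections $g$ of $\mathcal W[[\varepsilon]]$ with $\mathfrak D^\Gamma g=g\,\mathfrak D^{\Gamma'}$. This system is integrable. Modulo $\varepsilon$ it is governed by the fibrewise de Rham complex of $\operatorname{Sym}T_X$. Therefore the constant term identifies $\mathcal A(\Gamma,\Gamma')$ with $\mathcal O_X[[\hbar]]$, and the inverse is given by differential operators at each order.

These sheaves, with the product of $\mathcal W[[\varepsilon]]$, define $\mathcal A$. We use right modules.

### 5.2. From lattices to DQ-modules

Fix a finite affine cover of $X$ with connections $\Gamma$, and an integer $l\ge1$. Modulo $\varepsilon^{2l}$, the construction involves finitely many differential operators. So $\mathcal A/\hbar^l$, together with its map to $\mathcal W[\varepsilon]/\varepsilon^{2l}$, makes sense on a reduction. Take such a reduction with $r,p\ge2l+2$.

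The action of $-1\in Sp_{2n}$ gives $S$ a parity. For a graded lattice $N$ we therefore have a decomposition $\operatorname{red}N=F^{\rm ev}\oplus F^{\rm odd}$.

**Proposition 5.1.** *For a graded lattice $N$ there is a coherent $\mathcal A/\hbar^l$-module $P$, flat over $k[\hbar]/\hbar^l$, such that $P/\hbar P$ is an extension of $F^{\rm ev}$ by $F^{\rm odd}$.*

*Proof.* We work modulo $\varepsilon^{2l}$. The operators $\mathfrak D_i=\mathfrak D_i^\Gamma$ act on $S[\varepsilon]$.

(i) We first show that $\mathfrak D_i^p=0$. Put $\mathfrak g_q=\sum_j\varepsilon^j\mathcal W_{\le j+2-q}$, so that $[\mathfrak g_q,\mathfrak g_{q'}]\subset\mathfrak g_{q+q'}$. In a symplectic frame write $\mathfrak D_i=\xi+y$, with $\xi\in T_X\subset\mathfrak g_1$ and $y\in\varepsilon\partial_i+\mathfrak g_1$ divisible by $\varepsilon$. Commutators of length $q\ge2$ in $\xi,y$ lie in $\mathfrak g_q$.

By Jacobson's formula, $\mathfrak D_i^p-\xi^p-y^p\in\mathfrak g_p$. Now $\xi^p=0$ on $S$, while $y^p$ and $\mathfrak g_p$ are divisible by $\varepsilon^{p-2}$. This proves the claim.

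(ii) On $\mathcal H=\mathcal Hom_{\mathcal O[\varepsilon]}(S[\varepsilon],N/\varepsilon^{2l}N)$, set
$$z_i(u)=D_i\circ u-u\circ\mathfrak D_i .$$
By (4.3) and (i), the $z_i$ commute and $z_i^p=0$. Put $C=k[z_1,\dots,z_{2n}]/(z_i^p)$.

Modulo $\varepsilon$ we have $\mathcal H=\overline{\mathcal W}\otimes\operatorname{red}N$, and the $z_i$ act as partial derivatives on ordered monomials in the $\omega$-dual frame. So on small affine open sets $\mathcal H/\varepsilon\mathcal H$ is free over $C$, and the common kernel of the $z_i$ on it is $\operatorname{red}N$.

Since $\mathcal H$ is flat over $k[\varepsilon]/\varepsilon^{2l}$, it is then flat, hence free, over the local Artin ring $C[\varepsilon]/\varepsilon^{2l}$. It follows that the common kernel $\mathcal H^\Gamma$ of the $z_i$ is flat over $k[\varepsilon]/\varepsilon^{2l}$, with reduction $\operatorname{red}N$.

(iii) A section $g$ of $\mathcal A(\Gamma,\Gamma')$ maps $\mathcal H^\Gamma$ to $\mathcal H^{\Gamma'}$ by $u\mapsto u\circ g$, and preserves parity. The even parts of the $\mathcal H^\Gamma$ form the required module $P$. ∎

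### 5.3. The first-order obstruction

**Lemma 5.2.** *Let $X$ be projective over $\mathbb C$. Let $\mathcal N$ be a coherent $\mathcal A$-module without $\hbar$-torsion, supported in a Lagrangian subvariety, and put $F=\operatorname{gr}\mathcal N$. Then $v(F)=[F]$ in $H^*(X,\mathbb C)$.*

*Proof.* First-order deformations of $\operatorname{Coh}(X)$ are described in [To, §4] by classes
$$u\in H^2(\mathcal O_X)\oplus H^1(T_X)\oplus H^0(\wedge^2T_X).$$
We determine the shape of the class of $\mathcal A/\hbar^2$.

The section of $\mathcal A(\Gamma,\Gamma)$ with constant term $f$ is $f+\varepsilon f_1+\cdots$, where $f_1$ is the Hamiltonian vector field of $f$. So the first-order term of the product is $c\Pi$, where $\Pi$ is the Poisson bivector and $c\ne0$.

The section of $\mathcal A(\Gamma,\Gamma')$ with constant term $1$ is $1+\varepsilon g_1+\cdots$, where $g_1$ is homogeneous cubic. The commutator $[g_1,f_1]$ has no constant term. So the gluing maps are the identity modulo $\hbar^2$, and $u=(\alpha,0,c\Pi)$ for some $\alpha$.

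We now use two known facts. The obstruction to deforming $F$ along $u$ is $u\lrcorner\exp(\mathrm{at}_F)\in\operatorname{Ext}^2(F,F)$ ([To, §6], [Lo]). If this class vanishes, then $(\sqrt{\operatorname{td}X}\lrcorner u)\lrcorner v(F)=0$ [Hu, Th. B].

Here $\mathcal N/\hbar^2\mathcal N$ is a deformation of $F$, and $c_1(X)=0$. Let $v^q\in H^q(\Omega^q_X)$ be the components of $v(F)$. We obtain, for some $\alpha'\in H^2(\mathcal O_X)$,
$$c\,\Pi\lrcorner v^q+\alpha'\wedge v^{q-2}=0 .$$
We have $v^q=0$ for $q<n$. Also $\omega\wedge v^n=0$, because $v^n=[F]$ is a Lagrangian cycle. For $q>n$, the map $\omega\wedge(\Pi\lrcorner\,\cdot\,)$ is an automorphism of $\Omega^q_X$. Wedging the equation with $\omega$, we get $v^q=0$ for $q>n$ by induction. ∎

## 6. Proof of the main theorems and an example

### 6.1. Proof of Theorem 1.2

We may assume $v_1(F)=0$. Put $Z=[F]$, and choose $m$ at least as large as its multiplicities. Pass to a reduction on which $F$ stays pure and $\theta$-semistable, with the same numerical invariants. By Dirichlet's theorem we may take $p\equiv1\pmod d$.

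Let $\mathcal T$ be the set of $\theta$-semistable sheaves on this reduction with cycle $Z$ and $v_1=0$. It is stable under $\Phi$ and under reflexive hulls. For $F\in\mathcal T$, let $w(F)$ be the component of $e^{-\theta}v(F)$ of dimension $n-1$. For any line bundle $L$, formula (2.1) and Theorem 4.4 give
$$a_2(\Phi^iF\otimes L)=p^{2i}v_2(F)+p^i\int(\theta+L)\,w(F)\,H^{n-2}+C,\tag{6.1}$$
where $C$ is independent of $i$ and of $F\in\mathcal T$. By Theorem 2.1 the left side is bounded above as $i\to\infty$. Hence $v_2(F)\le0$ for every $F\in\mathcal T$. ∎

### 6.2. Proof of Theorem 1.3

If $F$ has $v_1=v_2=0$, then $v_2(F^{\vee\vee})$ is the degree of $F^{\vee\vee}/F$ in dimension $n-2$. By §6.1 this degree is zero, both over $\mathbb C$ and on the reduction. So we may assume that $F$ is reflexive.

Choose the reduction so that $F$ stays reflexive and the sheaves $\mathcal E^j(F)$ are flat over $R$ and commute with base change. To test numerical equivalence against a given vector bundle, include that bundle in the data. It is then enough to prove the assertions on the reduction.

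Let $\mathcal S\subset\mathcal T$ consist of the reflexive sheaves with $v_2=0$. As just shown, $\Psi F:=(\Phi F)^{\vee\vee}$ lies in $\mathcal S$ for $F\in\mathcal S$, and $\Psi F/\Phi F$ has dimension $\le n-3$.

**(i) The family $\mathcal S$ is bounded.** For $F\in\mathcal S$, (6.1) gives $\int(\theta+L)w(F)H^{n-2}\le0$ for every $L$. Taking positive and negative powers of $L$, we find $\int L\,w(F)H^{n-2}=0$ for every $L$. So $a_2$ is constant on $\mathcal S$, and Theorem 2.1 applies.

**(ii) For $F\in\mathcal S$, both $F$ and $\Phi F$ are Cohen–Macaulay.** We prove this at the points $x$ of codimension $c$ in $\Lambda$, by induction on $c$ and for all $F\in\mathcal S$ at once. For $c\le2$ it follows from $S_2$, since $\Phi F=\Psi F$ at $x$.

Let $c\ge3$. By induction, the $\ell_j(F)$ and $\ell_j(\Phi F)$ are finite for $j\ge1$, and $(\Psi F/\Phi F)_x$ has finite length. Hence, by Lemma 4.5,
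$$\ell_j(\Psi F)=\ell_j(\Phi F)\ge p^c\,\ell_j(F)\qquad(1\le j\le c-2).$$
By (i), the sheaves $\mathcal E^j(F)$ for $F\in\mathcal S$ form a bounded family. They have dimension $\le n-c$, so $\ell_j$ is bounded on $\mathcal S$. Iterating $\Psi$ shows that $\ell_j=0$ on $\mathcal S$ for $1\le j\le c-2$. For $j\ge c-1$ this holds by $S_2$. So every member of $\mathcal S$ is Cohen–Macaulay at $x$.

Applying this to $\Psi F$ gives $\ell_j(\Phi F)=0$ for $1\le j\le c-2$. By purity, $\ell_j(\Phi F)=0$ for $j\ge c$. Lemma 4.5 with $j=c-2$ and $j=c$ gives $t_{c-1}=t_c=0$. With $j=c-1$ it then gives $\ell_{c-1}(\Phi F)=0$. This completes the induction.

**(iii) The Mukai vector.** By (ii), $\Phi$ maps $\mathcal S$ to itself. For $j\ge1$ and a vector bundle $V$, the number $\int e^{-\theta}v(F)\operatorname{ch}_{n-j}(V)$ takes finitely many values on the bounded family $\mathcal S$. It is multiplied by $p^j$ under $\Phi$, so it is zero. Thus $e^{-\theta}v(F)\equiv Z$.

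The last assertion of the theorem follows, because a nonzero sheaf $F^{\vee\vee}/F$ of dimension $n-j$ has $v_j>0$. ∎

### 6.3. Proof of Theorem 1.4

**(a)** By Theorem 1.3 we may assume that $F$ is reflexive. For each $l$, apply Theorem 4.4 and Proposition 5.1 on a suitable reduction $R_l\to k_l$. We obtain a flat $\mathcal A/\hbar^l$-module $P_l$ over $k_l$.

The sheaf $P_l/\hbar P_l$ is an extension of two complementary summands of $\Phi F$. So it is semistable with cycle $[F]$. By §6.2(iii) it has the Hilbert polynomial of $F$.

It remains to return to $\mathbb C$. Choose the rings $R_l$ increasing, with union a countable algebraically closed subfield $k_0\subset\mathbb C$. Let $\mathbf K$ be the ultraproduct of the $k_l$ for a nonprincipal ultrafilter. It is an algebraically closed extension of $k_0$ with the cardinality of the continuum, so it is isomorphic to $\mathbb C$ over $k_0$. It suffices to construct $\mathcal M$ over $\mathbf K$.

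A finitely presented object over $\mathbf K$ is defined over a finitely generated subring $R'$. The inclusion $R'\subset\mathbf K$ comes from homomorphisms $R'\to k_l$ for almost all $l$, in the sense of the ultrafilter. We call the corresponding fibres the *components* of the object.

We construct inductively flat $\mathcal A/\hbar^j$-modules $Q_j$ over $\mathbf K$ with components $P_l/\hbar^jP_l$, such that $Q_{j+1}/\hbar^jQ_{j+1}=Q_j$.

For $j=1$, Theorem 2.1 shows that the sheaves $P_l/\hbar P_l$ occur in one family over a scheme of finite type over $R_1$. Their parameters define a $\mathbf K$-point of this scheme, and hence $Q_1$.

Suppose $Q_j$ is constructed. We have
$$\operatorname{Ext}^1_{\mathcal A/\hbar^{j+1}}(Q_j,Q_1)=\operatorname{Ext}^1_{\mathcal O_X}\big(Q_j\otimes^L_{\mathcal A/\hbar^{j+1}}\mathcal O_X,\;Q_1\big).$$
The derived tensor product is bounded above, and has coherent cohomology with projective support. After localizing a ring of definition $R'$, this Ext group is therefore free of finite rank and commutes with base change. So over $\mathbf K$ it is the ultraproduct of the Ext groups of the components.

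The modules $P_l/\hbar^{j+1}P_l$ are extensions of $P_l/\hbar^jP_l$ by $P_l/\hbar P_l$. Their classes thus define an extension $Q_{j+1}$ of $Q_j$ by $Q_1$. The map $Q_1\to Q_1$ induced by $\hbar^j$ is bijective, because its components are. Hence $Q_{j+1}$ is flat and reduces to $Q_j$.

The limit $\mathcal N=\varprojlim Q_j$ is a coherent $\mathcal A$-module without $\hbar$-torsion, and $\operatorname{gr}\mathcal N=Q_1$ has cycle $[F]$. Take $\mathcal M=\mathcal N[\hbar^{-1}]$.

**(b)** Apply Lemma 5.2 to a nonzero saturated submodule of a lattice. Its reduction has a nonzero Mukai vector, equal to its $n$-dimensional cycle. So this reduction has dimension $n$ and slope $0$.

Lemma 2.2 now gives a lattice $\mathcal N$ with $\operatorname{gr}\mathcal N$ pure and semistable. By Lemma 5.2, $v_j(\operatorname{gr}\mathcal N)=0$ for $j\ge1$. By Theorem 1.3, $\operatorname{gr}\mathcal N$ is Cohen–Macaulay. ∎

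### 6.4. Proof of the corollaries

*Corollary 1.5.* Choose lattices $\mathcal N,\mathcal N'$ as in Theorem 1.4(b). By Lemma 5.2, the Hilbert polynomial of $\operatorname{gr}\mathcal N$ is $\int_{[\mathcal M]}e^{tH}\sqrt{\operatorname{td}X}$. Effective cycles of bounded degree give finitely many such polynomials. By Theorem 2.1, the sheaves $\operatorname{gr}\mathcal N$ and $\operatorname{gr}\mathcal N'$ lie in bounded families, so their Ext groups have bounded dimension.

The complex $\operatorname{RHom}(\mathcal N,\mathcal N')$ is cohomologically complete, with reduction $\operatorname{RHom}(\operatorname{gr}\mathcal N,\operatorname{gr}\mathcal N')$. It is therefore perfect over $\mathbb C[[\hbar]]$ [KS12, §§1.5–1.6]. We conclude by semicontinuity. ∎

*Corollary 1.6.* The bundle $T_X|_A$ is an extension of trivial bundles, and $[X_b]$ is a specialization of $[A]$. So $\int_{[X_b]}e^{tH}\sqrt{\operatorname{td}X}$ is the Hilbert polynomial of $\mathcal O_A$.

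For $F$ as in (a), comparing the first three coefficients in (2.1) gives $v_1=v_2=0$. By Theorem 1.3, $F^{\vee\vee}$ is Cohen–Macaulay and has the same Hilbert polynomial as $F$. So the two sheaves coincide.

For (b), restrict the fibration to a smooth curve germ through $b$ with smooth generic fibre. Langton's theorem [HL, Th. 2.B.1] gives a semistable limit of the structure sheaf of the generic fibre. This limit is as in (a), with $r=1$. Apply Theorem 1.4(a). ∎

### 6.5. An example

Let $\dim X=4$. Let $\nu\colon\Sigma\to X$ be a morphism from a smooth connected projective surface, birational onto a Lagrangian surface $\Lambda$. Assume that $K_\Sigma=2L$ for a line bundle $L$.

The sheaf $F=\nu_*L$ is pure and generically of rank one on an integral surface, so it is semistable. Its Hilbert polynomial is
$$\tfrac12(\nu^*H)^2\,t^2+\chi(\mathcal O_\Sigma)-\tfrac18K_\Sigma^2+\operatorname{length}R^1\nu_*L .$$
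Thus $v_1(F)=0$ and $v_2(F)=\chi(F)-\frac1{24}\int_\Lambda c_2(X)$. Theorem 1.2 gives a lower bound for the signature of $\Sigma$:
$$K_\Sigma^2-8\chi(\mathcal O_\Sigma)\ \ge\ -\tfrac13\int_\Lambda c_2(X).$$
For an abelian fourfold this is the inequality $K_\Sigma^2\ge8\chi(\mathcal O_\Sigma)$, conjectured for all Lagrangian surfaces by Barja, Naranjo and Pirola [BNP]. Their conjecture is false in general [BPS], so the hypothesis on $K_\Sigma$ cannot be dropped.
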